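\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sz}{size}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
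\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title[Shifted powers in sums of Fibonacci numbers]{Shifted powers in sums of Fibonacci numbers, with shifts of optimal size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Exponential equation, Lucas sequence, shifted power, linear forms in logarithms, Subspace Theorem, moving targets}
\subjclass[2020]{Primary 11D61, Secondary 11B39, 11D75, 11J86, 11J87}

\begin{abstract}
Bennett, Patel and Siksek found all perfect powers of the form $F_n\pm2$. We study the equation $\pm F_{n_1}\pm\cdots\pm F_{n_k}+c=y^p$, where only $k$ is fixed and the shift may be as large as $|c|\le y^{p-1-\delta p}$. We bound $p$ effectively, and show that all but finitely many of these powers come from exact $p$-th powers in $\Q(\sqrt5)$. The exponent $p-1$ is best possible. For $k=2$ there are exactly four infinite families; in particular, $F_n\pm F_m+c$ represents infinitely many perfect powers if and only if $|c|\in\{2,10,288\}$. The general theorem holds for every Lucas sequence attached to a real quadratic unit.
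\end{abstract}
\maketitle

%------------------------------
\section{Introduction}
%------------------------------

By theorems of Peth\H{o} \cite{Pe} and of Shorey and Stewart \cite{ShSt1}, only finitely many terms of a non-degenerate binary recurrence are perfect powers. Under mild conditions this remains true after adding a fixed integer to each term \cite{ShSt2}. For the Fibonacci sequence, the powers $F_n$ were found by Bugeaud, Mignotte and Siksek \cite{BMS}, and the powers $F_n\pm1$ by the same authors with Luca \cite{BLMS}. Bennett, Patel and Siksek \cite{BPS} then proved that $F_n\pm2=y^p$ forces $|n|\in\{1,2,3,4,9\}$.

Much less is known when the shift varies. As $1$ and $2$ are Fibonacci numbers, a natural next equation is $F_n\pm F_m=y^p$. Luca and Patel \cite{LP} solved it for $n\equiv m\pmod 2$ and conjectured the full list of solutions. There are bounds for $n$ in terms of $y$ \cite{KKLL}, also for longer sums \cite{EEKT}, and in terms of the number of Zeckendorf digits of $y$ \cite{VZ}. Finiteness is deduced in \cite{KKLL} from the $abc$ conjecture. Effective forms of $abc$ are quoted as theorems in some very recent preprints (see \cite[Section 3.1]{Ten}); nothing below depends on them.

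In this paper we allow any fixed number of summands, together with an arbitrary shift almost as large as the gap between consecutive $p$-th powers. The setting is that of \cite{BPS}. Let $K\subset\R$ be a quadratic field, with conjugation $\alpha\mapsto\overline\alpha$, let $\eps>1$ be a unit of $\OO_K$, let $\gamma\in K^*$, and put
$$
u_n=\gamma\eps^n+\overline\gamma\,\overline\eps^{\,n}\qquad(n\in\Z).
$$
This covers the Lucas sequences of both kinds and their rational multiples. Given $k\ge1$ and $\delta>0$, we consider
\begin{equation}\label{eqn:main}
\sigma_1u_{n_1}+\cdots+\sigma_ku_{n_k}+c=y^p,\qquad |c|\le y^{\,p-1-\delta p},
\end{equation}
in integers $n_1\ge\cdots\ge n_k\ge0$ and $y,p\ge2$, signs $\sigma_i=\pm1$, and $c\in\Q$. A fixed coefficient in front of $y^p$ can be absorbed into $\gamma$. Throughout, we write
$$
S_t=\sigma_1\eps^{n_1}+\cdots+\sigma_t\eps^{n_t}\qquad(1\le t\le k).
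$$

Suppose that $p$ is fixed and that each gap $n_1-n_i$ is either bounded or comparable with $n_1$. Then one can expand $(\gamma S_k)^{1/p}$ by the binomial theorem and apply the Subspace Theorem, following Corvaja and Zannier \cite{CZ1}, \cite{CZ2}; see also \cite{KMN}. The difficulty lies in the gaps of intermediate size, which produce coefficients such as $(1+\eps^{-d})^{1/p}$ with $d\to\infty$ and $d=o(n_1)$. These do not lie in a fixed number field, so the theorems on moving targets of Vojta \cite{Vo} and of Ru and Vojta \cite{RV} do not apply. The same gaps prevent the usual estimates for linear forms in logarithms from bounding $p$.

In their work on powers with four binary digits, Corvaja and Zannier \cite{CZ3} handled one such radical by Pad\'e approximation; see also \cite{DNR}. We take from them the idea of viewing the radical as a value of a fixed power series. Our approach is to give each scale of gaps its own variables, first in an interpolation determinant and then in Schmidt's proof of the Subspace Theorem.

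%------------------------------
\section{Shifted powers in sums of Fibonacci and Lucas terms}
%------------------------------

Our main result is as follows.

\begin{thm}\label{thm-main}
There are constants $C_1$ and $C_2$, depending only on $k$, $\delta$, $\gamma$ and $\eps$, with $C_1$ effectively computable, such that every solution to \eqref{eqn:main} has $p\le C_1$, and every solution with $y>C_2$ has the following two properties.
\begin{enumerate}
\item[(i)] For some $t\le k$, the number $\gamma S_t$ is the $p$-th power of a positive element of $K$.
\item[(ii)] The integer $y$ is a quotient of two sums, each of at most $C_2$ terms $\pm u_n$ with $n\in\Z$.
\end{enumerate}
\end{thm}

The exponent $p-1$ in \eqref{eqn:main} cannot be increased for any $p$, because every positive integer is within $py^{p-1}$ of some $y^p$. Condition (i) does produce solutions. If $\gamma S_k=\omega^p$ with $0<\omega\in\OO_K$, we may add $pj$ to every index and take $y=\Tr(\omega\eps^j)$, and then $c=O(y^{p-2})$ as $j\to\infty$.

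Now let $\eps=(1+\sqrt5)/2$ and $\gamma=1/\sqrt5$, so that $u_n=F_n$, and let $L_n=\eps^n+\overline\eps^{\,n}$. For two summands we can list the families.

\begin{thm}\label{thm-two}
Let $\delta>0$. The inequality
$$
|F_n\pm F_m-y^p|>y^{\,p-1-\delta p}
$$
holds for all integers $n\ge m\ge0$ and $y,p\ge2$, apart from finitely many exceptions and the following families, in which $j$ is a positive integer:
$$
\begin{array}{l|l|l}
F_n\pm F_m & y & p\\ \hline
F_{pj+1}+F_{pj-1} & L_j & \text{any}\\
F_{2j+5}+F_{2j-5} & 5F_j & 2\\
F_{2j+12}-F_{2j-12} & 12L_j & 2\\
F_{3j+6}-F_{3j-6} & 2L_j & 3
\end{array}
$$
\end{thm}

\begin{cor}\label{cor:shift}
Let $c\in\Z$. The equation $F_n\pm F_m+c=y^p$ has infinitely many solutions with $n\ge m\ge0$ and $y,p\ge2$ if and only if $|c|\in\{2,10,288\}$.
\end{cor}

For $c=0$ and any number of summands we can say more. Let $\wt(N)$ be the least number of terms in a representation $N=\sum\pm F_{n_i}$.

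\begin{thm}\label{thm-exact}
Fix $k$, and consider the pairs of integers $y,p\ge2$ with $\wt(y^p)\le k$. Then $\wt(y)$ is bounded, and all but finitely many pairs have $p\le k-1$. If $k=3$, all but finitely many pairs are of the form $(y,p)=(L_j,2)$.
\end{thm}

The bound $k-1$ is attained for $k=3$ and $k=4$, since
$$
L_j^2=F_{2j+1}+F_{2j-1}+(-1)^jF_3,\qquad
L_j^3=F_{3j+1}+F_{3j-1}+(-1)^j(F_{j+4}-F_{j-4}).
$$

The constant $C_2$ and the finite exceptional sets are ineffective. So we do not recover the explicit list in \cite{BPS}, nor do we prove that the list in \cite{LP} is complete.

Sections~\ref{sec:logs} and~\ref{sec:p} bound $p$. Sections~\ref{sec:scales} to~\ref{sec:product} prove the approximation result needed for fixed $p$, and the last two sections deduce the theorems. We write $h$ for the absolute logarithmic height, taken projectively for forms and subspaces.

%------------------------------
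\section{Linear forms in logs of different scales}\label{sec:logs}
%------------------------------

In the following estimate, a number of large height costs little if it is correspondingly close to $1$. The notation of this section is local to it.

\begin{prop}\label{prop:logs}
For each $n\ge0$ there is an effectively computable $C(n)$ with the following property. Let $\xi,\eta_1,\dots,\eta_n$ be positive elements of $K$, and let $p\ge1$ and $b_1,\dots,b_n$ be integers with $|b_i|\le p$. Let $R\ge\max\{2,\log p\}$, $H\ge\max\{1,h(\xi)\}$ and $a_1,\dots,a_n\in[1,H]$ satisfy
$$
h(\eta_i)\le Ra_i,\qquad|\log\eta_i|\le Re^{-a_i}\qquad(1\le i\le n).
$$
If $\Lambda=p\log\xi-\sum b_i\log\eta_i$ is non-zero, then $\log|\Lambda|\ge-R^{C(n)}H$.
\end{prop}

We use Schneider's method with Laurent's interpolation determinants \cite{La}. Enlarging the radius when the logarithms are small is a classical device; here each variable has its own radius. Weighted determinants also appear in recent work on irrationality exponents, such as \cite{LJZ}. We need the following special case of \cite[Th\'eor\`eme 2.1]{Ph}. For a subspace $V\subseteq\CC^n$, call $J\subseteq\{1,\dots,n\}$ a \emph{basis} if the standard vectors $\be_j$, $j\in J$, form a basis of $\CC^n/V$.

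\begin{thm}[Philippon]\label{thm:Ph}
Let $\Sigma$ be a finite subset of the group $\CC^n\times\CC^*$ containing the identity, and let $\Sigma'$ be the set of sums of $n+1$ of its elements. Suppose that a non-zero polynomial in $z_1,\dots,z_n,Y$, with partial degrees bounded by the positive integers $D_1,\dots,D_n,\ell$, vanishes on $\Sigma'$. Then there is a proper subgroup $V\times T$, with $V$ a subspace and $T=\{1\}$ or $\CC^*$, such that for every basis $J$ the set $\Sigma$ meets at most $c(n)\,\ell\prod_{j\in J}D_j$ of its cosets. Here $c(n)$ is effectively computable.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:logs}]
We use induction on $n$, the case $n=0$ being Liouville's inequality. Implied constants depend only on $n$. After enlarging $R$ to at most a bounded power of itself, we may suppose that it is a sufficiently large integer. Put
$$
\ell=2R^{2n},\quad M=R\ell,\quad L=M^{n+1},\quad N_i=\lceil2LH/a_i\rceil,\quad D_i=MN_i,\quad U=2LMH.
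$$
Then $N_i>L$ and $U\le a_iD_i\le2U$. With $\bb=(b_1,\dots,b_n)$, let $\Sigma$ consist of the points
$$
\left(\bj+a\bb/p,\ \eta_1^{j_1}\cdots\eta_n^{j_n}\xi^a\right),\qquad0\le j_i<N_i,\quad0\le a\le L.
$$
Consider the matrix of values on $\Sigma'$ of the $D=\ell D_1\cdots D_n$ polynomials
\begin{equation}\label{eqn:rows}
\binom{pz_1}{\tau_1}\cdots\binom{pz_n}{\tau_n}Y^t,\qquad0\le\tau_i<D_i,\quad0\le t<\ell.
\end{equation}

\emph{Suppose first that its rank is less than $D$.} Theorem~\ref{thm:Ph} gives a subgroup $V\times T$ such that $\Sigma$ meets at most $L\prod_{j\in J}N_j$ cosets, for every basis $J$. If $V=\CC^n$, then $T=\{1\}$ and there are at most $L$ cosets. This forces $\xi=\eta_1=\cdots=\eta_n=1$, contrary to $\Lambda\ne0$. So $V\ne\CC^n$, and for every basis $J$ the image of $\Sigma$ in $\CC^n/V$ has between $\prod_JN_j$ and $L\prod_JN_j$ elements.

Fix a basis $J$ and $j\in J$. Let $\lambda$ be the coordinate along $\be_j$ in this basis, and put $\lambda_i=\lambda(\be_i)$. Let $\mathbf v$ be $\bb/p$, or $\be_i$ with $i\notin J$. The vectors $a\mathbf v+\sum_{r\in J}t_r\be_r$ with $0\le a\le L$ and $0\le t_r<N_r$ are too many to be distinct modulo $V$. Hence $\lambda(\mathbf v)$ is rational, with denominator at most $L$. If $i\notin J$ and $\lambda_i\ne0$, then replacing $j$ by $i$ gives another basis. The same argument for that basis shows that $1/\lambda_i$ has denominator at most $L$, so $|\lambda_i|\le L$. Comparing the counts for the two bases gives $1/L\le N_i/N_j\le L$, so $1/(2L)\le a_i/a_j\le2L$.

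Thus there is a positive integer $q\le L^n$ for which $q_i=q\lambda_i$ and $q_0=\sum q_ib_i/p$ are integers of size $R^{O(1)}$. As $q_j=q$, we have
$$
q\Lambda=p\log\left(\xi^q\eta_j^{-q_0}\right)-\sum_{i\ne j}b_i\log\left(\eta_i^q\eta_j^{-q_i}\right).
$$
The inductive hypothesis applies to this form, with $R^{O(1)}$ and $R^{O(1)}H$ in place of $R$ and $H$, and with $\min\{a_i,a_j\}$ in place of $a_i$ whenever $q_i\ne0$. It gives the required bound.

\emph{Suppose now that the rank is $D$}, and let $\Delta\ne0$ be a minor of order $D$. On $\Sigma'$ we have $pz_i\in\Z$ and $|z_i|\le\rho_i:=2(n+1)N_i\le D_i$. Using $|\binom w\tau|\le e^{d}(1+|w|/d)^{d}$ for $\tau\le d$, we see that the binomial coefficients in \eqref{eqn:rows} are at most $e^{O(RU)}$ on the whole polydisc $|z_i|\le e^{a_i}\rho_i$. Also $\ell Lh(\xi)\le U$, $\ell N_ih(\eta_i)\le2U$ and $\log D=O(U)$. So Liouville's inequality gives
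\begin{equation}\label{eqn:lower}
\log|\Delta|\ge-O(DRU).
\end{equation}

Assume that $|\Lambda|\le e^{-R^2U}$. Replace $Y$ in \eqref{eqn:rows} by $\prod\eta_i^{z_i}$. This multiplies each entry by $e^{-ta\Lambda/p}$ with $ta=O(\ell L)$, and so changes it by at most $e^{O(RU)-R^2U}$. The resulting entire functions are at most $e^{O(RU)}$ on the polydisc above, because $\ell e^{a_i}\rho_i|\log\eta_i|\le M\rho_i=O(U)$. Now discard the terms of their Taylor series that have degree at least $R^2D_i$ in some $z_i$. By Cauchy's inequalities, this again changes each entry by at most $e^{O(RU)-R^2U}$. What remains is a matrix of rank at most $R^{2n}D_1\cdots D_n=D/2$. Expanding $\Delta$ by multilinearity in the rows, we get
$$
\log|\Delta|\le O(DRU)-DR^2U/2.
$$
For large $R$ this contradicts \eqref{eqn:lower}. Hence $\log|\Lambda|>-R^2U\ge-R^{O(1)}H$.
\end{proof}

%------------------------------
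\section{A bound for $p$}\label{sec:p}
%------------------------------

In this section implied constants are effective and depend only on $k$, $\gamma$ and $\eps$. If $S_t=0$, then the first $t$ terms in \eqref{eqn:main} add up to $\Tr(\gamma S_t)=0$. Deleting them does not change the later $S_i$. \emph{We therefore assume from now on that no $S_t$ vanishes.}

\begin{lem}\label{lem:cancel}
We have $|S_t|\asymp\eps^{n_1}$ for $1\le t\le k$, and $\sum\sigma_iu_{n_i}=\gamma S_k+O(1)$.
\end{lem}
\begin{proof}
Only the lower bound needs proof, and we use induction on $t$. If $\eps^{n_t}\le|S_{t-1}|/2$, then $|S_t|\ge|S_{t-1}|/2$. Otherwise $n_1-n_t=O(1)$, so $S_t\eps^{-n_1}$ lies in a computable finite set of non-zero numbers.
\end{proof}

\begin{prop}\label{prop:plarge}
There is an effectively computable $C=C(k,\gamma,\eps)$ such that
$$
|y^p-\sigma_1u_{n_1}-\cdots-\sigma_ku_{n_k}|>y^{\,p-(\log p)^C}
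$$
whenever $y\ge2$ and $p\ge C$. In particular, $p$ is effectively bounded in \eqref{eqn:main}.
\end{prop}
\begin{proof}
Let $p$ be large. The conjugate of $\gamma S_t$ is bounded, so $|\gamma S_t|\ne y^p$ for all $t$. Write $|y^p-\gamma S_k|=y^pe^{-E}$. By Lemma~\ref{lem:cancel}, it is enough to show that $E\le(\log p)^{O(1)}\log y$. We may assume that $E\ge1$, and then $\eps^{n_1}\asymp y^p$.

Write $n_1=pj+r$ with $0\le r<p$, and put $\xi=y\eps^{-j}$, so that $h(\xi)\ll\log y$. Put $a_t=1+(n_1-n_t)\log\eps$ and $a_{k+1}=\infty$. By Lemma~\ref{lem:cancel}, the numbers $\eta_1=|\gamma|$ and $\eta_t=|S_t/S_{t-1}|$, for $t\ge2$, satisfy $h(\eta_t)\ll a_t$ and $|\log\eta_t|\ll e^{-a_t}$. The form
$$
\Lambda_t=\log\frac{y^p}{|\gamma S_t|}=p\log\xi-r\log\eps-\sum_{i\le t}\log\eta_i
$$
satisfies $0<|\Lambda_t|\ll e^{-E}+e^{-a_{t+1}}$. Apply Proposition~\ref{prop:logs} with $R=\log p$, giving $\eps$ the parameter $a=1$. We obtain
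$$
\min\{E,a_{t+1}\}\le(\log p)^{O(1)}\max\{\log y,a_t\}\qquad(1\le t\le k).
$$
Since $a_1=1$, at most $k$ applications of this inequality give the bound for $E$.
\end{proof}

%------------------------------
\section{Separating the scales}\label{sec:scales}
%------------------------------

From now on $p\ge2$ is fixed, and we study sequences of solutions. To avoid passing repeatedly to subsequences, we fix a non-principal ultrafilter on the positive integers. Every quantity may depend on an index $\nu$, unless it is called \emph{fixed}. Assertions are meant for all $\nu$ in some member of the ultrafilter, and limits and the symbols $O$, $o$, $\ll$ are taken along it. Thus every real quantity has a limit in $[-\infty,\infty]$, and a bounded integer is fixed. The numbers of terms and of variables in the statements below are fixed.

We are given a quantity $H\to\infty$. A number is \emph{negligible} if it is $O(e^{-c_0H})$ for some fixed $c_0>0$. A \emph{term} is a number $x=\alpha\eps^t$ with $\alpha\in K^*$, $h(\alpha)=o(H)$ and $t=O(H)$ an integer. Its \emph{rate} is $\lim H^{-1}\log|x|$. The conjugate $\overline x$ has the opposite rate, and a sum of terms of equal rate is either zero or a term of that rate. The letters $c_1,c_2,\dots$ denote fixed positive numbers.

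\begin{prop}\label{prop:key}
Let $\eta>0$ satisfy
\begin{equation}\label{eqn:eta}
\eta^p=\kappa\Big(1+\sum_i\kappa_i\eps^{-d_i}\Big),
\end{equation}
where $\kappa,\kappa_i\in K$ are fixed and the integers $d_i$ satisfy $d_i\to\infty$ and $d_i=o(H)$. Let $x=x_1+\cdots+x_M$ be a sum of terms with rates $\lambda_1>\cdots>\lambda_M$, where $\lambda_1>0$. If $y-\eta x$ is negligible for some $y\in\Z$, then $\eta\in K$.
\end{prop}

The proof ends in Section~\ref{sec:product}. Note that $\eta\asymp1$ and $h(\eta)=o(H)$.

Normalize the absolute values of $K$ so that the two real ones are the usual ones and the product formula holds. For a Laurent polynomial $Q$ over $K$, let $\|Q\|_v$ be the sum of the absolute values of its coefficients if $v$ is real, and their maximum otherwise. These norms are submultiplicative. Put $\sz(Q)=\sum_v\log\max\{1,\|Q\|_v\}$.

\begin{lem}\label{lem:scales}
There are a fixed $s\ge0$ and scales $1=H_0,H_1,\dots,H_s,H_{s+1}=H$ with $H_l=o(H_{l+1})$, tuples $\bw_l$ of even powers of $\eps$ with exponents $O(H_l)$, and Laurent polynomials $g_l(\bW_l)$ over $K$ with fixed supports, such that
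$$
\eta^p=\kappa\prod_{l=1}^s\big(1+g_l(\bw_l)\big)
$$
and the following hold.
\begin{enumerate}
\item[(a)] $\sz(g_l)=o(H_l)$.
\item[(b)] For each fixed integer vector $\bn\ne0$, the limit of $H_l^{-1}\log\bw_l^{\bn}$ is non-zero. It is negative if $\bW_l^{\bn}$ occurs in $g_l$.
\end{enumerate}
\end{lem}
\begin{proof}
Sort the $d_i$ into classes by order of magnitude, with $d_i\asymp H_l$ in the $l$-th class. Let $\Sigma_l$ be $1+\sum\kappa_i\eps^{-d_i}$, summed over the first $l$ classes. Then $\Sigma_l\to1$ and $h(\Sigma_l)=O(H_l)$, and
$$
\Sigma_l/\Sigma_{l-1}=1+\sum_{d_i\asymp H_l}\kappa_i\Sigma_{l-1}^{-1}\eps^{-d_i}.
$$
Choose a $\Z$-basis $(\beta_j)$ of the subgroup of $\R$ generated by the limits of $d_i/H_l$ in this class. Let $\bw_l$ have the coordinates $\eps^{2\lfloor\beta_jH_l/2\rfloor}$. Each $\eps^{-d_i}$ in the class is a fixed monomial in $\bw_l$ times $\eps^{o(H_l)}$. Absorbing the last factor into the coefficient defines $g_l$.
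\end{proof}

We write $\bw=(\bw_1,\dots,\bw_s)$, $\bW=(\bW_1,\dots,\bW_s)$ and
$$
G(\bW)=\prod_l\big(1+g_l(\bW_l)\big),\qquad G^*(\bW)=\overline G(\bW^{-1}),\qquad\theta=\kappa^{1/p}.
$$
A bar on a polynomial or series conjugates its coefficients. Thus $\eta=\theta\,G(\bw)^{1/p}$ with $\theta$ fixed. As $\overline\bw=\bw^{-1}$, we have $G^*(\bw)=\overline{G(\bw)}\ne0$.

%------------------------------
\section{Reducing to a hyperplane}\label{sec:hyper}
%------------------------------

We first remove any term of rate zero. Multiply $x$ and $y$ by the integer $\eps^t+\overline\eps^{\,t}$, where $\eps^t$ has a small positive rate different from every $|\lambda_i|$. Then $y-\eta x$ remains negligible, no term of rate zero occurs, and the leading term cannot cancel. Collect terms of equal rate, discard those of negative rate, and multiply by a common denominator of size $e^{o(H)}$. We may thus assume that
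$$
\lambda_1>\cdots>\lambda_M>0,\qquad x_i\in\OO_K.
$$

The rest of this section is Schmidt's reduction to the penultimate minimum \cite{Sch}. Let $n=2M+1$ and index the coordinates of $\R^n$ by $0,\pm1,\dots,\pm M$. Let $\cL$ be the lattice given by $X_0\in\Z$, $X_i\in\OO_K$ and $X_{-i}=\overline{X_i}$. It contains the point $\bx$ with coordinates $x_0=y$, $x_i$ and $x_{-i}=\overline{x_i}$. Define
$$
E_\pm\bX=(X_{\pm1}+\cdots+X_{\pm M})\,\be_0.
$$
Let $\Delta(s_+,s_-)$ be the diagonal map that fixes $X_0$ and multiplies $X_{\pm i}$ by $s_\pm$ for $i>0$. Then
\begin{equation}\label{eqn:commute}
(1-\eta s_\pm^{-1}E_\pm)\,\Delta(s_+,s_-)=\Delta(s_+,s_-)\,(1-\eta E_\pm).
\end{equation}
This identity will let us vary $\eta$ independently at the two real places of $K$.

Put $A_i=|x_i|$ for $i\ne0$ and $A_0=e^{-c_1H}$, with $c_1$ so small that $\bx$ lies in the parallelepiped
$$
|((1-\eta E_+)\bX)_i|\le A_i\qquad(-M\le i\le M).
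$$
Its volume is $e^{-c_1H+o(H)}$. Let $\mu_1\le\cdots\le\mu_n$ be its successive minima for $\cL$, attained at independent points $\bg_1,\dots,\bg_n$. The parallelepiped lies between balls of radii $e^{\pm O(H)}$, so $\log\mu_i=O(H)$. As $\mu_1\le1$, Minkowski's second theorem gives a fixed $q$, with $1\le q<n$, such that
$$
\mu_{q+1}\ge e^{c_2H}\max\{1,\mu_q\}.
$$
The span $\cV$ of $\bg_1,\dots,\bg_q$ is defined over $K$ and contains $\bx$. Our aim is to show that $h(\cV)=o(H)$.

We pass to $\bigwedge^{n-q}\R^n=\R^N$, with coordinates $X_I$ indexed by the sets $I$ of $n-q$ indices. The hyperplane
$$
\cH=\{\bX\;:\;\bX\wedge\bg_1\wedge\cdots\wedge\bg_q=0\}
$$
has the same height as $\cV$. We keep the name $\Delta$ for the induced diagonal map. Since $E_\pm$ has rank one, the map induced by $1-zE_\pm$ is linear in $z$, and we again write it as $1-zE_\pm$. Its inverse is $1+zE_\pm$, and \eqref{eqn:commute} still holds. The coordinate $(E_\pm\bX)_I$ vanishes if $0\notin I$; if $0\in I$, it is a signed sum of coordinates $X_{I'}$ with $0\notin I'$.

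\begin{lem}\label{lem:basis}
There are a basis $\bb_1,\dots,\bb_{N-1}\in\OO_K^N$ of $\cH$ and numbers $B_I>0$, with $\log B_I=O(H)$ and $\prod_IB_I\le e^{-c_3H}$, such that for all $j$ and $I$,
$$
|((1-\eta E_+)\bb_j)_I|\le B_I,\qquad|((1-\eta E_-)\overline{\bb_j})_I|\le B_{-I}.
$$
\end{lem}
\begin{proof}
Let $\mu_1'\le\cdots\le\mu_N'$ be the minima of $|((1-\eta E_+)\bX)_I|\le\prod_{i\in I}A_i$ for the lattice $\bigwedge^{n-q}\cL$. By Mahler's theorem on compound bodies \cite[Chapter IV, Theorem 7A]{Sch}, up to bounded factors they are the products of $n-q$ of the $\mu_i$, and are attained at the corresponding wedge products of the $\bg_i$. Hence $\mu_N'/\mu_{N-1}'\gg e^{c_2H}$, and the lattice points outside $\cH$ have norm at least $\mu_N'$.

Put $\rho_i=\min\{\mu_i',\mu_{N-1}'\}$. Both $\rho_i$ and $\mu_i'/\rho_i$ are non-decreasing. So, by Davenport's lemma \cite[Chapter IV, Theorem 3A]{Sch}, we can multiply the sides by $\rho_1,\dots,\rho_N$, in some order, so that the new minima are $\asymp\mu_i'/\rho_i$. The new volume is $\asymp\mu_{N-1}'/\mu_N'$. The first $N-1$ new minima are bounded, while lattice points outside $\cH$ have new norm at least $\mu_N'/\mu_{N-1}'$. A bounded dilation therefore gives the $B_I$, the $\bb_j$ and the first inequality. The second follows because, on $\cL$, conjugation is the permutation $i\mapsto-i$ of the coordinates, and this permutation interchanges $E_+$ and $E_-$.
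\end{proof}

%------------------------------
\section{The auxiliary polynomial}\label{sec:aux}
%------------------------------

Fix $C_3$ so that $e^{-C_3H}(1+\max_j|\bb_j|)\le\min_IB_I$. In the complex region where each coordinate satisfies $1/2\le|W/w|\le2$, Lemma~\ref{lem:scales} gives $|g_l(\bW_l)|\le e^{-c_4H_l}$. Truncate the binomial series for each $(1+g_l)^{1/p}$ after $O(H/H_l)$ terms and multiply the results. We obtain a Laurent polynomial $f$ over $K$ such that, in this region,
\begin{equation}\label{eqn:trunc}
|f(\bW)-G(\bW)^{1/p}|\le e^{-C_3H}.
\end{equation}
The exponents of $\bW_l$ in $f$ are bounded in absolute value by an integer $k_l\asymp H/H_l$. Since $p^{2i}\binom{1/p}{i}\in\Z$, we have
\begin{equation}\label{eqn:sizef}
\sz(f)\ll\sum_l\frac H{H_l}\big(1+\sz(g_l)\big)=o(H).
\end{equation}

\subsection{Counting monomials}
Let $A$ be a large fixed integer, and let $r\ge1$. Call a monomial $\bX^{\bj}\bW^{\bn}$ \emph{admissible} if it has degree $r$ in $\bX$ and, for each $l$, its exponents in $\bW_l$ have absolute value at most
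$$
k_l\Big(Ar-\sum_{I\ni0}j_I\Big).
$$
By the description of $E_\pm$ above, the span of the admissible monomials is stable under the substitutions $\bX\mapsto(1+\theta f(\bW^{\pm1})E_\pm)\bX$. Give each monomial the two weights
$$
\omega_\pm=\sum_Ij_I\log B_{\pm I}\pm\log\bw^{\bn}.
$$
For given $\bj$, the admissible $\bn$ form a set symmetric about $0$, whose size varies with $\bj$ only by a factor $1+O(1/A)$. Hence the mean of either weight over the admissible monomials is
$$
\frac rN\sum_I\log B_I+O(rH/A),
$$
with an implied constant independent of $A$ and $r$. Fix $A$ so large that this is at most $-2c_5rH$. Each individual weight is then $O(rH)$.

We now use $m$ values of the index $\nu$ at once, marked by superscripts $(1),\dots,(m)$, with $H^{(1)}<\cdots<H^{(m)}$. Each has its own variables $\bX^{(a)}$, $\bW^{(a)}$. Put
$$
D=H^{(m)},\qquad r^{(a)}=\lceil D/H^{(a)}\rceil.
$$
Consider the products of $m$ admissible monomials, one for each superscript, and add their weights. Each total weight has mean at most $-2c_5mD$ and variance $O(mD^2)$. By Chebyshev's inequality we can fix $m\ge2$, independently of the chosen indices, so that for each sign the proportion of products with $\omega_\pm>-c_5mD$ is at most $1/(4p)$.

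Given $\varrho>0$, choose the indices in a member of the ultrafilter on which all the preceding estimates hold, with each quantity $o(X)$ at most $\varrho X$. Since $H_1\to\infty$, we can also arrange that $H^{(a)}\le\varrho H_1^{(a+1)}$. Until the end of the proof of Lemma~\ref{lem:height}, the symbol $o$ refers to $\varrho\to0$, and implied constants are independent of $\varrho$. In the list
\begin{equation}\label{eqn:list}
1,\ H_1^{(1)},\dots,H_s^{(1)},H^{(1)},\ H_1^{(2)},\dots,H^{(2)},\ \dots,\ H^{(m)}
\end{equation}
each entry is $o$ of the next. Substitutions written without superscripts are made in all $m$ sets of variables.

\begin{lem}\label{lem:siegel}
There is a non-zero $\OO_K$-linear combination $P(\bX,\bW)$ of these products, with $\sz(P)=o(D)$, such that every monomial of
\begin{align*}
P_+(\bY,\bW)&=P\big((1+\theta f(\bW)E_+)\bY,\bW\big),\\
P_-(\bY,\bW)&=\overline P\big((1+\theta f(\bW^{-1})E_-)\bY,\bW\big)
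\end{align*}
has $\omega_+\le-c_5mD$ and $\omega_-\le-c_5mD$, respectively. The absolute values of the coefficients of $P_\pm$ have sum at most $e^{o(D)}$.
\end{lem}
\begin{proof}
As $\theta^p\in K$, each coefficient of $P_+$ has the form $\sum_{i<p}\theta^i\ell_i$, where the $\ell_i$ are $K$-linear forms in the coefficients of $P$. It therefore vanishes under $p$ linear conditions over $K$. After conjugating the conditions, the same is true for $P_-$. By the choice of $m$, there are at most half as many conditions as unknowns. The number of unknowns is $D^{O(1)}$. By \eqref{eqn:sizef}, the system has height $\ll\sum_ar^{(a)}(1+\sz(f^{(a)}))=o(D)$. Siegel's lemma gives $P$, and the same estimate bounds the coefficients of $P_\pm$.
\end{proof}

\subsection{Vanishing along the hyperplanes}
We let $\bW$ move away from $\bw$, and move the hyperplane with it. For each superscript take new variables $T_1,\dots,T_{N-1}$, $Z$ and $\bV=(\bV_1,\dots,\bV_s)$, and a standard basis vector $\be\notin\cH$. Put $\bW=\bw(1+\bV)$, coordinate by coordinate, and
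$$
s_+=\left(\frac{G(\bW)}{G(\bw)}\right)^{-1/p},\qquad
s_-=\left(\frac{G^*(\bW)}{G^*(\bw)}\right)^{-1/p}.
$$
These are power series in $\bV$ with constant term $1$. Their coefficients lie in $K$, whether or not $\eta$ does. Define
$$
\Phi=P\Big(\Delta(s_+,s_-)\Big(\sum_jT_j\bb_j+Z\be\Big),\ \bw(1+\bV)\Big)\in K[\bT,Z][[\bV]].
$$
The \emph{order} of a monomial is its weighted degree, where $Z^{(a)}$ counts $H^{(a)}$, each variable in $\bV_l^{(a)}$ counts $H_l^{(a)}$, and the $T_j^{(a)}$ count $0$.

\begin{lem}\label{lem:vanish}
Every monomial occurring in $\Phi$ has order at least $c_6D$.
\end{lem}
\begin{proof}
The $l$-th factors of $G(\bW)/G(\bw)$ and $G^*(\bW)/G^*(\bw)$ have the form
$$
1+\sum_{\bn}\alpha_{\bn}\big((1+\bV_l)^{\bn}-1\big),
$$
with $\bn$ in a fixed finite set and $h(\alpha_{\bn})=O(H_l)$. For each place $v$ put $\rho_{v,l}=\epsilon_v/\max\{1,|\alpha_{\bn}|_v\}$, the maximum being over the coefficients of both factors. Here $\epsilon_v=|p|_v^2$ if $v$ is finite, and $\epsilon_v$ is a small fixed number if $v$ is real. Then
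\begin{equation}\label{eqn:radii}
\sum_v\log(1/\rho_{v,l})=O(H_l).
\end{equation}

Let $v$ be finite. Use the Gauss norm with radius $\rho_{v,l}$ for $\bV_l$ and radius $1$ for $\bT$ and $Z$. The series $s_\pm$ have norm $1$. Since $P$ and the $\bb_j$ are integral and the coordinates of $\bw$ are units, $\Phi$ has norm at most $1$.

Let $v$ be the given real place, and take complex values with $|T_j|\le1$, $|Z|\le e^{-C_3H}$ and $|\bV_l|\le\rho_{v,l}$. Then $s_\pm$ converge and are bounded, and $\theta G(\bW)^{1/p}=\eta/s_+$. Let $\bX$ be the first argument of $P$ in $\Phi$, and put $\bY=(1-\theta f(\bW)E_+)\bX$. By \eqref{eqn:trunc}, \eqref{eqn:commute} and the choice of $C_3$,
$$
\bY=\Delta(s_+,s_-)(1-\eta E_+)\sum_jT_j\bb_j+O\big(\min_IB_I\big).
$$
So $|Y_I|\ll B_I$ by Lemma~\ref{lem:basis}. All exponents in $P_+$ are $o(D)$, and hence each monomial of $P_+$ is at most $e^{\omega_++o(D)}$ at $(\bY,\bW)$. Therefore
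$$
|\Phi|=|P_+(\bY,\bW)|\le e^{-c_5mD+o(D)}.
$$

At the other real place we must bound $\overline\Phi=\overline P(\bX',\bW')$ on the corresponding polydisc, where
$$
\bX'=\Delta(\overline s_+,\overline s_-)\Big(\sum_jT_j\overline{\bb_j}+Z\be\Big),\qquad\bW'=\bw^{-1}(1+\bV).
$$
By the definition of $G^*$, we have $\theta G(\bW'^{-1})^{1/p}=\eta/\overline s_-$. The same argument shows that $\bY=(1-\theta f(\bW'^{-1})E_-)\bX'$ satisfies $|Y_I|\ll B_{-I}$. So $|\overline\Phi|=|P_-(\bY,\bW')|\le e^{-c_5mD+o(D)}$.

Now let $\phi\ne0$ be the coefficient of a monomial of order $\varpi$. The product formula, Cauchy's inequalities and \eqref{eqn:radii} give
$$
0=\sum_v\log|\phi|_v\le-2c_5mD+o(D)+O(\varpi).
$$
Thus $\varpi\gg D$.
\end{proof}

%------------------------------
\section{Applying the product theorem}\label{sec:product}
%------------------------------

We use Faltings' product theorem \cite{Fa}, in the form given by Evertse \cite[Corollary to Theorems 1 and 2]{Ev}. That corollary provides a proper subvariety with the bounds below, and one passes to a hypersurface through its Chow form.

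\begin{thm}[Faltings, Evertse]\label{thm:product}
Given a product $\PP^{n_1}\times\cdots\times\PP^{n_t}$ with $t\ge2$, and $\tau>0$, there is a constant $C$ with the following property. Let $Q\ne0$ be a multihomogeneous polynomial over $K$ of positive degrees $d_1,\dots,d_t$, with $d_i\ge Cd_{i+1}$. Let $\cZ_i\subseteq\PP^{n_i}$ be irreducible subvarieties over $\overline\Q$. Suppose that every partial derivative of $Q$ of orders $(j_1,\dots,j_t)$ with $\sum j_i/d_i\le\tau$ vanishes on $\cZ_1\times\cdots\times\cZ_t$. Then, for some $i$, a non-zero form of degree at most $C$, with coefficients in a number field of degree at most $C$ and of height at most $C(d_1+h(Q))/d_i$, vanishes on $\cZ_i$.
\end{thm}

\begin{lem}\label{lem:height}
We have $h(\cV)=o(H)$.
\end{lem}
\begin{proof}
Suppose not. Then $h(\cH)\ge c_7H$, and we may assume this at each of the $m$ chosen indices. Take new variables $R_\pm^{(a)}$ and form the product of
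$$
P\big(\Delta(\zeta_+R_+,\zeta_-R_-)\bX,\bW\big)
$$
over all $p^{2m}$ choices of $p$-th roots of unity $\zeta_\pm^{(a)}$. It has coefficients in $\OO_K$ and involves only $p$-th powers of the new variables. Substitute $R_+^p=1/G(\bW)$ and $R_-^p=1/G^*(\bW)$. Clear denominators, using powers of $G^{(a)}G^{*(a)}$ with exponents $O(r^{(a)})$ and a monomial in $\bW$. No factor of the product is identically zero, so we obtain a polynomial $Q(\bX,\bW)\ne0$ over $K$. As $\sz(G)=\sz(G^*)=o(H)$, we have $\sz(Q)=o(D)$.

The polynomial $Q$ is homogeneous of degree $p^{2m}r^{(a)}\asymp D/H^{(a)}$ in $\bX^{(a)}$. It has degree $O(D/H_l^{(a)})$ in $\bW_l^{(a)}$, and we homogenize this group of variables to a degree $\asymp D/H_l^{(a)}$. Order the groups as in \eqref{eqn:list}. Then $d_1=o(D)$ and $d_{i+1}=o(d_i)$.

Choose $p$-th roots and put $\Delta_0=\Delta(G(\bw)^{1/p},G^*(\bw)^{1/p})$. By construction,
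$$
Q\Big(\Delta_0\Big(\sum_jT_j\bb_j+Z\be\Big),\ \bw(1+\bV)\Big)
$$
is a multiple of $\Phi$ in $\CC[\bT,Z][[\bV]]$. So all its monomials have order at least $c_6D$. Hence Theorem~\ref{thm:product} applies, with a fixed $\tau$, to the product of the points $(1:\bw_l^{(a)})$ and the hyperplanes $\Delta_0^{(a)}\cH^{(a)}$. The constant $C$ does not depend on $\varrho$. We may therefore suppose the indices chosen so that $|\log\bw_l^{\bn}|\ge c_8H_l$ for all $\bn\ne0$ with entries in $[-C,C]$; this is possible by Lemma~\ref{lem:scales}(b).

Suppose that the form given by the theorem vanishes at a point $(1:\bw_l^{(a)})$. Its height is $o(H_l^{(a)})$, so its non-zero coefficients have ratios of absolute value $e^{o(H_l^{(a)})}$. The values of its monomials differ by factors of at least $e^{c_8H_l^{(a)}}$. One term then dominates the others, which is impossible.

So the form vanishes on some $\Delta_0^{(a)}\cH^{(a)}$, and has height $o(H^{(a)})$. The linear form defining this hyperplane divides it, and also has height $o(H^{(a)})$, by Gelfond's inequality. The entries of $\Delta_0^{(a)}$ have height $o(H^{(a)})$ as well. Thus $h(\cH^{(a)})=o(H^{(a)})$, a contradiction for small $\varrho$.
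\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
By Lemma~\ref{lem:height}, the Pl\"ucker coordinates of $\cV$ give a non-trivial relation
$$
a_0y=\sum_{i=1}^M\left(a_ix_i+a_{-i}\overline{x_i}\right),\qquad a_i\in K,\quad h(a_i)=o(H).
$$
The non-zero terms on the right have distinct rates, so $a_0\ne0$, and we may take $a_0=1$. Comparing with $\eta x$ and dividing by $x_1$, we see that $\eta-a_1$ is negligible. This number has degree at most $2p$ and height $o(H)$. By Liouville's inequality it is zero.
\end{proof}

%------------------------------
\section{Roots of short sums}
%------------------------------

Let $\cS$ be the ring of sums $\sum_{i=1}^q\kappa_i\eps^{e_i}$, where $q$ and $\kappa_i\in K$ are fixed and the integers $e_i$ may vary. It is stable under conjugation. Let $\cF$ be its field of fractions. By combining exponents whose difference is bounded, we can put each element in \emph{reduced form}, with $\kappa_i\ne0$ and $e_i-e_{i+1}\to\infty$.

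\begin{lem}\label{lem:laurent}
Given finitely many integers $e_i$, there is a tuple $\bz$ of even powers of $\eps$, satisfying no fixed non-trivial polynomial relation over $K$, such that $\eps^{e_i}=\eps^{r_i}\bz^{\bn_i}$ with $r_i$ and $\bn_i$ fixed. Consequently $\cS$ is integrally closed.
\end{lem}
\begin{proof}
Modulo the fixed integers, the $e_i$ generate a torsion-free abelian group. Choose a basis, represented by even integers, and use it for the exponents of $\bz$. Every fixed non-trivial monomial in $\bz$ tends to $0$ or $\infty$, so every fixed non-zero polynomial has a dominant term at $\bz$. Hence any finitely many elements of $\cS$ lie in a subring isomorphic to a Laurent polynomial ring over $K$.
\end{proof}

\begin{lem}\label{lem:head}
Let $\Sigma=\sum\kappa_i\eps^{e_i}\in\cS$ be positive and in reduced form, with all $e_i=O(H)$ and $e_1\gg H$. Let its \emph{head} $\Sigma_0$ be the part of the sum with $e_1-e_i=o(H)$. Suppose that $y\in\Z$ and $y-\Sigma^{1/p}$ is negligible. Then $\Sigma_0^{1/p}\in K$. If moreover $\Sigma_0^{1/p}\in\cF$, then $y\in\cF$.
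\end{lem}
\begin{proof}
Put $j=\lfloor e_1/p\rfloor$ and $\eta=\Sigma_0^{1/p}\eps^{-j}$, which has the form \eqref{eqn:eta}. The number $\Sigma/\Sigma_0-1$ is a sum of terms of negative rate, all in $\cF$. Truncate the binomial series for $(\Sigma/\Sigma_0)^{1/p}$ at a large fixed order. We find that $\Sigma^{1/p}-\eta x$ is negligible, where $x$ is a sum of terms in $\cF$ with distinct rates and leading term $\eps^j$. Proposition~\ref{prop:key} gives $\eta\in K$.

Let $x_+$ be the part of $x$ of positive rate, and $x_0$ the part of rate zero. Since $\overline{\eta x_+}$ is negligible, so is $y-\Tr(\eta x_+)-\eta x_0$. The rational number $y-\Tr(\eta x_+)$ therefore has absolute value at most $e^{o(H)}$, and its denominator is also $e^{o(H)}$. So $y-\Tr(\eta x_+)-\eta x_0$ has height $o(H)$, and Liouville's inequality gives
$$
y=\Tr(\eta x_+)+\eta x_0.
$$
If $\eta\in\cF$, this lies in $\cF$.
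\end{proof}

\begin{lem}\label{lem:root}
If $\omega\in K$ and $\omega^p\in\cS$, then $\omega\in\cS$.
\end{lem}
\begin{proof}
Let $\omega\ne0$, write $\omega^p=\sum_{i=1}^q\kappa_i\eps^{e_i}$ in reduced form, and use induction on $q$. Multiplying $\omega$ by a fixed integer and a power of $\eps$, we may assume that $0<\omega\in\OO_K$ and $0\le e_1<p$. If $q=1$, then $\omega$ is fixed.

Otherwise take $H=e_1-e_q$, so that $|\overline\omega|\ll\eps^{H/2}$. For $j=H$ and $j=H+1$, the integer $y_j=\Tr(\omega\eps^j)$ differs negligibly from $\omega\eps^j$. The head of $\omega^p\eps^{pj}$ has fewer than $q$ summands. Its $p$-th root lies in $K$ by Lemma~\ref{lem:head}, and hence in $\cS$ by induction. The same lemma now gives $y_j\in\cF$. As
$$
y_{H+1}-\overline\eps\,y_H=(\eps-\overline\eps)\,\omega\eps^H,
$$
we have $\omega\in\cF$, and so $\omega\in\cS$ by Lemma~\ref{lem:laurent}.
\end{proof}

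%------------------------------
\section{Completing the proofs of Theorems~\ref{thm-main}, \ref{thm-two} and~\ref{thm-exact}}
%------------------------------

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We may assume that $\delta<1/2$. Proposition~\ref{prop:plarge} gives $C_1$. Suppose that no $C_2$ exists. Then for each $\nu$ there is a solution with $y>\nu$ for which (i) fails, or (ii) fails with $C_2=\nu$. Along the ultrafilter, $p$ and the signs are fixed. Put $H=\log y$. By Lemma~\ref{lem:cancel} we have $|y^p-\gamma S_k|\ll y^{p-1-\delta p}$, so $\eps^{n_1}\asymp y^p$ and
\begin{equation}\label{eqn:close}
|y-(\gamma S_k)^{1/p}|\ll y^{-\delta p}.
\end{equation}
The head of $\gamma S_k$ is $\gamma S_t$, where $t$ is the last index with $n_1-n_t=o(H)$. Lemma~\ref{lem:head} gives (i).

By Lemma~\ref{lem:root}, $(\gamma S_t)^{1/p}\in\cS$. So Lemma~\ref{lem:head} gives $y=A/B$ with $A,B\in\cS$. Multiplying both by $\eps$ if necessary, we have $\Tr B\ne0$ and $y=\Tr A/\Tr B$. As $\gamma$ and $\gamma\eps$ span $K$ over $\Q$, both traces are combinations of boundedly many $u_n$ with fixed rational coefficients. Clearing denominators gives (ii) with a fixed number of terms. This is a contradiction.
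\end{proof}

For the remaining proofs, $\eps=(1+\sqrt5)/2$ and $\gamma=1/\sqrt5$.

\begin{proof}[Proof of Theorem~\ref{thm-two}]
Consider a case in which the inequality fails. Then $p$ is bounded, and each $y$ allows only finitely many $(n,m)$. So we may take $y$ large. The valuation at $\sqrt5$ rules out $t=1$ in Theorem~\ref{thm-main}(i). Hence $\eps^n\pm\eps^m=\sqrt5\,\omega^p$ with $0<\omega\in K$, and valuations show that $\omega\in\OO_K$.

Since $\eps^2\equiv-1\pmod{\sqrt5}$, it follows that $n-m=2d$ for some $d\ge1$ and that the sign is $-(-1)^d$. Thus $\omega^p=F_d\,\eps^{m+d}$. The quotient $\omega/\overline\omega$ is then a unit of norm $1$, say $\pm\eps^{2j}$, and $m+d=pj$. So $\omega_0=\omega\eps^{-j}$ satisfies
$$
\omega_0^p=F_d,\qquad\overline{\omega_0}=\pm\omega_0.
$$
By \cite{BMS}, the only positive perfect powers in the Fibonacci sequence are $F_1=F_2=1$, $F_6=8$ and $F_{12}=144$. If $\omega_0\in\Z$, we conclude that $\omega_0=1$ or $(\omega_0,p)\in\{(2,3),(12,2)\}$.

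Otherwise $\omega_0=b\sqrt5$ with $b\in\Z$, and $p$ is even. The same theorem forces $p=2$. From $F_d=5b^2$ we get $d=5g$ and
$$
b^2=F_{5g}/5=F_g\left(5F_g^4+5(-1)^gF_g^2+1\right).
$$
The factors are coprime, so both are squares and $g\in\{1,2,12\}$. The second factor is $11$ for $g=2$, and is $3$ modulo $7$ for $g=12$. Hence $g=1$ and $\omega_0=\sqrt5$.

Finally, $F_n\pm F_m=\Tr(\omega^p)=F_dL_{pj}$. As $\overline\omega\to0$, \eqref{eqn:close} gives $y=\Tr(\omega_0\eps^j)$ for large $y$. The four values of $\omega_0$ give the four families.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shift}]
Take $\delta=1/4$. By Theorems~\ref{thm-main} and~\ref{thm-two}, all but finitely many solutions have bounded $p$ and lie in the four families. For $p\ge3$, the shift in these families has absolute value $\asymp\eps^{(p-2)j}$, which tends to infinity. For $p=2$ we have
\begin{gather*}
L_j^2=L_{2j}+2(-1)^j,\qquad(5F_j)^2=5L_{2j}-10(-1)^j,\\
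(12L_j)^2=144L_{2j}+288(-1)^j.
\end{gather*}
So the shifts that occur infinitely often are exactly $\pm2$, $\pm10$ and $\pm288$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-exact}]
The exponent is bounded by Theorem~\ref{thm-main}. If one of the assertions fails, there is a sequence of counterexamples with $p$ fixed and $y\to\infty$ (with $\wt(y)\to\infty$, for the first assertion). Write $y^p=\sum_{i=1}^k\sigma_iF_{n_i}$, adding terms $F_0$ if needed. By Lemma~\ref{lem:root}, $y\in\cS$. By Lemma~\ref{lem:laurent}, $y=\phi(\bz)$ and $\eps^{n_i}=\eps^{r_i}\bz^{\bn_i}$, where $\phi$ is a fixed Laurent polynomial with
\begin{equation}\label{eqn:identity}
\sqrt5\,\phi(\bZ)^p=\sum_{i=1}^k\sigma_i\left(\eps^{r_i}\bZ^{\bn_i}-\overline\eps^{\,r_i}\bZ^{-\bn_i}\right).
\end{equation}
As $p\ge2$, Gauss's lemma shows that $\phi$ has coefficients in $\OO_K=\Z[\eps]$. As $y=\overline y$, the coefficients of $\bZ^{\bn}$ and $\bZ^{-\bn}$ are conjugate. So $y$ is a fixed integer plus a fixed integral combination of Lucas numbers. Since $L_n=F_{n+1}+F_{n-1}$, the weight $\wt(y)$ is bounded.

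Every coefficient in \eqref{eqn:identity} is divisible by $\sqrt5$, and so is not a unit. Hence each pair $\bZ^{\pm\bn}\ne1$ occurring in $\phi^p$ uses at least two indices $i$, while a constant term uses at least one. Thus $\phi^p$ has at most $k$ monomials. On the other hand, $\phi$ is non-constant with symmetric support, so it is not a monomial. Substitute powers of one variable for $\bZ$, keeping the monomials of $\phi$ distinct. Then $\phi^p$ has a non-zero root of multiplicity at least $p$. By a Vandermonde determinant, it has at least $p+1$ monomials; this is Haj\'os's lemma. So $p\le k-1$.

If $k=3$, then $p=2$ and $\phi^2$ has exactly three monomials. One of them is constant, so some $n_i$ is fixed. We now apply Theorem~\ref{thm-two} to the other two terms, with the shift $\pm F_{n_i}$. As $10$ and $288$ are not Fibonacci numbers, the proof of Corollary~\ref{cor:shift} shows that $y=L_j$. Thus no sequence of counterexamples exists.
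\end{proof}

\begin{thebibliography}{99}

\bibitem{BPS} M. A. Bennett, V. Patel and S. Siksek, \emph{Shifted powers in Lucas--Lehmer sequences}, Res. Number Theory \textbf{5} (2019).

\bibitem{BLMS} Y. Bugeaud, F. Luca, M. Mignotte and S. Siksek, \emph{Fibonacci numbers at most one away from a perfect power}, Elem. Math. \textbf{63} (2008), 65--75.

\bibitem{BMS} Y. Bugeaud, M. Mignotte and S. Siksek, \emph{Classical and modular approaches to exponential Diophantine equations I. Fibonacci and Lucas perfect powers}, Ann. of Math. \textbf{163} (2006), 969--1018.

\bibitem{CZ1} P. Corvaja and U. Zannier, \emph{On the rational approximations to the powers of an algebraic number: solution of two problems of Mahler and Mend\`es France}, Acta Math. \textbf{193} (2004), 175--191.

\bibitem{CZ2} P. Corvaja and U. Zannier, \emph{$S$-unit points on analytic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005), 76--92.

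\bibitem{CZ3} P. Corvaja and U. Zannier, \emph{Finiteness of odd perfect powers with four nonzero binary digits}, Ann. Inst. Fourier \textbf{63} (2013), 715--731.

\bibitem{DNR} Darsana N, P. S. Nair and S. S. Rout, \emph{Perfect powers with few digits and $S$-unit coefficients}, arXiv:2610.08310.

\bibitem{EEKT} B. Earp-Lynch, S. Earp-Lynch, O. Kihel and P. Tiebekabe, \emph{Powers as Fibonacci sums}, arXiv:2608.04445.

\bibitem{Ev} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. \textbf{73} (1995), 215--248.

\bibitem{Fa} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. \textbf{133} (1991), 549--576.

\bibitem{KKLL} S. Kebli, O. Kihel, J. Larone and F. Luca, \emph{On the nonnegative integer solutions to the equation $F_n\pm F_m=y^a$}, J. Number Theory \textbf{220} (2021), 107--127.

\bibitem{KMN} A. Kulkarni, N. M. Mavraki and K. D. Nguyen, \emph{Algebraic approximations to linear combinations of powers: an extension of results by Mahler and Corvaja--Zannier}, arXiv:1511.08525.

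\bibitem{La} M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants II}, Acta Arith. \textbf{133} (2008), 325--348.

\bibitem{LJZ} J. Liu, K. Jiang and P. Zhang, \emph{Irrationality exponents of logarithms of positive rational numbers}, arXiv:2610.10192.

\bibitem{LP} F. Luca and V. Patel, \emph{On perfect powers that are sums of two Fibonacci numbers}, J. Number Theory \textbf{189} (2018), 90--96.

\bibitem{Pe} A. Peth\H{o}, \emph{Perfect powers in second order linear recurrences}, J. Number Theory \textbf{15} (1982), 5--13.

\bibitem{Ph} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986), 355--383.

\bibitem{RV} M. Ru and P. Vojta, \emph{Schmidt's subspace theorem with moving targets}, Invent. Math. \textbf{127} (1997), 51--65.

\bibitem{Sch} W. M. Schmidt, \emph{Diophantine Approximation}, Lecture Notes in Math. \textbf{785}, Springer, 1980.

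\bibitem{ShSt1} T. N. Shorey and C. L. Stewart, \emph{On the Diophantine equation $ax^{2t}+bx^ty+cy^2=d$ and pure powers in recurrence sequences}, Math. Scand. \textbf{52} (1983), 24--36.

\bibitem{ShSt2} T. N. Shorey and C. L. Stewart, \emph{Pure powers in recurrence sequences and some related Diophantine equations}, J. Number Theory \textbf{27} (1987), 324--352.

\bibitem{Ten} \emph{Ten existential witnesses for the integers in the rationals}, preprint, arXiv:2612.50279.

\bibitem{Vo} P. Vojta, \emph{Roth's theorem with moving targets}, Amer. J. Math. \textbf{118} (1996), 989--996.

\bibitem{VZ} I. Vukusic and V. Ziegler, \emph{On sums of two Fibonacci numbers that are powers of numbers with limited Hamming weight}, arXiv:2302.08303.

\end{thebibliography}

\end{document}
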